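\documentclass{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{frontmatter}
\title{A Finite-Codimension Class of Vector Fields with No Finite-Order Stability Test and No Subanalytic Lyapunov Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give an explicit 23-jet of a vector field on $\R^4$ such that no extension of it, to any order, determines the stability of the origin. Every extension is shared by an unstable polynomial vector field, a stable polynomial vector field, and an asymptotically stable analytic one. Stability therefore fails to be finitely determined on a set of finite codimension. Almost every polynomial vector field of large degree with this jet is stable, but none admits a subanalytic Lyapunov function even locally.
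\end{abstract}
\end{frontmatter}

\section{Introduction and Motivation}

Consider a dynamical system
\begin{equation}\label{eq:system}
\dot X=f(X),
\end{equation}
where $f$ is real analytic near the origin of $\R^n$ and $f(0)=0$. The origin is \emph{stable} if trajectories that start close enough to it remain in any prescribed neighborhood of it. It is \emph{locally asymptotically stable} (LAS) if, in addition, all nearby trajectories converge to it. A \emph{local Lyapunov function} will mean a continuous function that vanishes at the origin, is positive elsewhere in a neighborhood, and does not increase along trajectories.

The classical way to test stability is to examine the Taylor expansion of $f$ one order at a time. The \emph{$\ell$-jet} of $f$ is its Taylor polynomial of degree $\ell$ at the origin. We call a jet \emph{neutral} if it is shared by a stable and an unstable analytic vector field, and \emph{decisive} otherwise. The same definitions can be made for asymptotic stability. A Hurwitz linear part is decisive. In the first critical cases the linear part is neutral and one computes Lyapunov quantities until one of them is nonzero. Each time this procedure fails to stop, the coefficients of $f$ satisfy one more equation.

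Arnold \cite{arnold_local} turned this experience into a definition (see also \cite[Ch.~3]{arnold_ilyashenko}). The stability problem is \emph{algebraically solvable} if two requirements are met:
\begin{enumerate}
\item[(R1)] for every $\ell$, the sets of stable, unstable and neutral $\ell$-jets are semialgebraic;
\item[(R2)] the codimension of the set of neutral $\ell$-jets tends to infinity with $\ell$.
\end{enumerate}
Arnold showed that (R1) fails \cite{arnold_unsolvability}, and Ilyashenko showed that it still fails with ``semianalytic'' in place of ``semialgebraic'' \cite{ilyashenko}. Arnold then asked whether any algorithm decides stability of polynomial vector fields with rational coefficients \cite{arnold_problems}. Negative answers were recently given by Korda \cite{korda} for stability and by Shevchenko, Liu and Liu \cite{sll} for asymptotic stability of homogeneous vector fields.

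These results show that the dependence of stability on the coefficients can be very complicated. They leave (R2) untouched. That requirement says that outside a set of infinite codimension, which generic finite-parameter families avoid, stability is \emph{some} function of finitely many Taylor coefficients, computable or not.

There is a parallel question for Lyapunov functions. Stable polynomial vector fields need not admit a global polynomial Lyapunov function \cite{akp}, or a local analytic one \cite{bacciotti_rosier}. Ahmadi and El Khadir \cite{aek} showed that the latter can happen with rational coefficients, and Liu and Fitzsimmons \cite{liu_fitzsimmons} gave a homogeneous example with no polynomial Lyapunov function. However, the example of \cite{aek} has the Lyapunov function
$$W(x,y)=\frac{x^4+y^4}{x^2+y^2},$$
which also shows that its 7-jet is decisive. Asymptotically stable homogeneous polynomial vector fields always have a rational Lyapunov function as well \cite{aek_homogeneous}. One could thus hope that rational functions, or at least semialgebraic or subanalytic ones, suffice outside a set of infinite codimension.

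Our contribution is to show that both hopes fail in every dimension $n\ge4$. We exhibit a single jet on $\R^4$ \emph{all} of whose extensions are neutral, so the codimension in (R2) stays bounded. No vector field with this jet has a subanalytic Lyapunov function, although almost every polynomial one of large degree is stable. Unlike undecidability, this obstruction does not depend on a model of computation, because the answer is not contained in any finite part of the Taylor series.

The closest earlier work that we know of is by Takens \cite{takens,takens_analytic}, who constructed jets none of whose extensions determine the topological type of the phase portrait. That property is weaker than ours, since vector fields of different topological types may well all be unstable. Our construction rests on the delayed loss of stability in a slow passage through a Hopf bifurcation, discovered by Shishkova \cite{shishkova} and Neishtadt \cite{neishtadt}. The delay is known to be governed by terms smaller than every power of the small parameter. We build a singular point at which such a passage is repeated at every scale and controls stability.

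\section{The Main Result}

We write points of $\R^4$ as $X=(z,w)$, with $z=(x,y)\in\R^2$ and $w\in\R^2$, and we let $J$ be the rotation of $\R^2$ by $\pi/2$. Let $f_0$ be the vector field
\begin{equation}\label{eq:f0}
\begin{aligned}
\dot z&=\big(y^2+|z|^{10}\big)Jz+\big(|z|^{16}-|z|^6|w|^2\big)z,\\
\dot w&=Jw+\big(x-|w|^2\big)w.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:main}
Let $f$ be any analytic vector field with the same 23-jet as $f_0$, and let $\ell\ge23$.
\begin{enumerate}
\item[(a)] Some polynomial vector field with the same $\ell$-jet as $f$ is unstable. Its coefficients are rational if those of the jet are.
\item[(b)] For every sufficiently large $D$, Lebesgue-almost every polynomial vector field of degree at most $D$ with the same $\ell$-jet as $f$ is stable.
\item[(c)] Some entire vector field with the same $\ell$-jet as $f$ is LAS.
\item[(d)] The field $f$ has no local Lyapunov function that is H\"older continuous and bounded below by a power of $|X|$. In particular, it has no subanalytic local Lyapunov function.
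\end{enumerate}
\end{theorem}

Part (d) covers polynomial, analytic, continuous rational and continuous piecewise polynomial functions.

\begin{corollary}\label{cor:codim}
For every $n\ge4$ there is an integer $c$ with the following property. For all $\ell\ge23$, the space of $\ell$-jets on $\R^n$ contains an affine subspace of codimension $c$ whose elements are neutral both for stability and for asymptotic stability. Moreover, there is an open set of $c$-parameter families of analytic vector fields in which every family has a member all of whose jets are neutral.
\end{corollary}

The idea is as follows. The variable $z$ is a slow clock that spends most of each turn near the $x$-axis. The variable $w$ is a fast oscillator, damped while $x<0$ and amplified while $x>0$. The radius of the clock grows slowly if $w$ stays negligible, and shrinks if $w$ becomes excited. Which of these happens depends on the gap between the solutions that are small in the past and those that are small in the future. Terms of arbitrarily high order can close this gap. They can also open it by a tiny amount, which is then amplified by a factor larger than $\exp(|z|^{-5})$.

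Throughout, $z=(r\cos\theta,r\sin\theta)$ and
$$\Omega(\theta,r)=y^2+|z|^{10}=r^2\sin^2\theta+r^{10}.$$
We denote by $F=(F_z,F_w)$ the Taylor polynomial of $f$ of degree $\ell$.

\subsection{Proof of parts (a) and (d)}\label{sec:unstable}

For a polynomial map $h:\R^2\to\R^2$ with $h=O(|z|^{24})$, let
$$R_h(z)=F_w(z,h(z))-Dh(z)\,F_z(z,h(z)).$$
We have $R_0=O(|z|^{24})$. Since $F_w=Jw+O(|X|^2)$ and $F_z=O(|X|^3)$, adding to $h$ a homogeneous term $p$ of degree $j\ge24$ changes $R_h$ by $Jp+O(|z|^{j+1})$. As $J$ is invertible, we can choose $h$ degree by degree so that $R_h=O(|z|^{\ell+1})$. The polynomial vector field
$$f_-=F-(0,R_h(z))$$
has the same $\ell$-jet as $f$, and has rational coefficients if $F$ does. It leaves the graph of $h$ invariant, and on this graph $\dot r=r^{17}+O(r^{24})$. It therefore has a trajectory $X(t)$ with $|X(t)|\asymp|t|^{-1/16}$ as $t\to-\infty$. This proves (a).

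Suppose now that $V$ is a local Lyapunov function for $f$ that is H\"older with exponent $\alpha$ and satisfies $V(X)\ge|X|^N$ near the origin. Construct $f_-$ with $\ell$ so large that $\alpha(\ell+1)>N+16$. The time-one maps of $f$ and $f_-$ differ by $O(|X|^{\ell+1})$, and $V$ does not increase under the first. Hence, for $t$ near $-\infty$,
$$V(X(t))\le V(X(t-1))+C|t|^{-\alpha(\ell+1)/16}.$$
Iterating towards $-\infty$ gives $V(X(t))\le C|t|^{1-\alpha(\ell+1)/16}=o(|t|^{-N/16})$, which contradicts $V\ge|X|^N$. By the \L ojasiewicz inequality \cite{bierstone_milman}, a continuous subanalytic function that is positive away from the origin is locally H\"older and bounded below by a power of $|X|$. This proves (d). \qed

\subsection{One turn of the clock}\label{sec:turn}

In this subsection and the next we study an arbitrary field $f_0+g$, where $g$ is holomorphic on a fixed ball around the origin of $\C^4$ and satisfies $|g(X)|\le C_0|X|^{24}$. All constants, and all thresholds for ``small'', depend only on the ball and on $C_0$. Statements about trajectories refer to real $g$.

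Let $K=\{r>0,\ |w|^2\le2r\}$. At small points with $|w|^2\ge2r$ we have $\frac{d}{dt}|w|^2\le-\frac12|w|^4$. Where $|w|^2=2r>0$ we also have $\dot r=O(|w|^{16})$. Thus, near the origin, trajectories cannot leave $K$ through the surface $|w|^2=2r$. A trajectory that starts close to the origin either converges to it with $|w|$ decreasing and never meets $K$, or enters $K$ close to the origin. So it is enough to study trajectories in $K$.

In $K$ we have $g=O(r^{24}+r^{11}|w|^2)=O(r^{12})$. Consequently
\begin{equation}\label{eq:polar}
\dot r=(1+O(r))\,r^{17}-(1+O(r))\,r^7|w|^2,\qquad \dot\theta=(1+O(r))\,\Omega(\theta,r).
\end{equation}
Using $Cr^{11}|w|^2\le|w|^3+C'r^{33}$, we also get
\begin{equation}\label{eq:w}
x|w|-2|w|^3-Cr^{24}\le\tfrac{d}{dt}|w|\le x|w|+Cr^{24},
\end{equation}
with one-sided derivatives where $w=0$. For $\eps>0$, direct integration gives
\begin{equation}\label{eq:integrals}
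T:=\int_0^{\pi/2}\frac{d\theta}{\Omega(\theta,\eps)}=\frac{\pi}{2\eps^6\sqrt{1+\eps^8}},\qquad
\int_0^{\pi/2}\frac{\eps\cos\theta\,d\theta}{\Omega(\theta,\eps)}=\frac{\arctan\eps^{-4}}{\eps^5}.
\end{equation}

Consider a piece of a trajectory in $K$ on which $\theta$ varies by at most $4\pi$, and on which $r=\eps(1+O(\eps))$ at some point, with $\eps$ small. Since $\dot r=O(r^8)$, equations \eqref{eq:polar} and \eqref{eq:integrals} give the following facts.
\begin{itemize}
\item The piece lasts a time $O(\eps^{-6})$, and $r=\eps(1+O(\eps))$ throughout.
\item Between any two of its points, $r$ increases by at most $C\eps^{11}$.
\item Between consecutive multiples of $\pi/2$ in $\theta$, the coordinate $x$ has constant sign and $\int|x|\,dt\ge\frac32\eps^{-5}$.
\end{itemize}
We call a \emph{passage} a time at which $\theta\equiv-\pi/2 \pmod{2\pi}$ and the trajectory has already spent half a turn in $K$. At a passage the oscillator changes from being damped to being amplified.

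\subsection{The gap function}\label{sec:gap}

Fix a small $\eps$. Define $\theta(\tau)$ by $d\theta/d\tau=\Omega(\theta,\eps)$ and $\theta(0)=-\pi/2$. As $\tau$ runs over $[-T,T]$, the angle $\theta$ runs over $[-\pi,0]$. We use $\tau$ as the independent variable and set
$$r=\eps+\eps^8u,\qquad w=\eps^8v.$$
We allow $u\in\C$ and $v\in\C^2$ with $|u|,|v|<8$, reading $|z|^2$ and $|w|^2$ in \eqref{eq:f0} as polynomials. On this domain $\dot r=O(\eps^{17})$, $g=O(\eps^{24})$, and
$$\dot\theta=\Omega(\theta,r)+O(\eps^{23})=(1+O(\eps^7))\,\Omega(\theta,\eps).$$
The system therefore takes the form
\begin{equation}\label{eq:scaled}
\frac{du}{d\tau}=N_u(\tau,u,v),\qquad \frac{dv}{d\tau}=(J+\eps\cos\theta)\,v+N_v(\tau,u,v),
\end{equation}
where $N=(N_u,N_v)$ is holomorphic in $(u,v)$ and is $O(\eps^7)$. By Cauchy's estimates, its derivative in $(u,v)$ is $O(\eps^7)$ for $|u|,|v|\le6$. Note that $\eps^7T=O(\eps)$.

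Let
$$\Phi(\tau,s)=\exp\Big((\tau-s)J+\int_s^\tau\eps\cos\theta(\sigma)\,d\sigma\Big).$$
Its norm is at most $1$ when $s\le\tau\le0$ and when $0\le\tau\le s$. For $|u_0|<4$, consider on $[-T,0]$ (sign $-$) and on $[0,T]$ (sign $+$) the equations
\begin{equation}\label{eq:bvp}
u(\tau)=u_0+\int_0^\tau N_u\,ds,\qquad v(\tau)=\int_{\pm T}^\tau\Phi(\tau,s)N_v\,ds.
\end{equation}
Their right-hand side is a contraction, with constant $O(\eps)$, of the set of continuous functions with $|u-u_0|\le1$ and $|v|\le1$. Let $(u_\pm,v_\pm)$ be the fixed points. They solve \eqref{eq:scaled} with $u_\pm(0)=u_0$ and $v_\pm(\pm T)=0$, and $v_\pm=O(\eps)$. We define the \emph{gap function}
\begin{equation}\label{eq:gap}
\Delta_\eps(u_0)=v_-(0)-v_+(0)=\int_{-T}^T\Phi(0,s)N_v\,ds,
\end{equation}
where $N_v$ is evaluated along $(u_-,v_-)$ for $s<0$ and along $(u_+,v_+)$ for $s>0$. The function $\Delta_\eps$ takes values in $\C^2$, is bounded by $1$, and is real for real data. It is holomorphic in $u_0$ and in any parameters on which $g$ depends holomorphically.

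We say that a radius $\eps+\eps^8u_0$, with $u_0\in[-1,1]$, is \emph{$\eps$-damping} if
$$|\Delta_\eps(u_0)|>\exp(-\eps^{-5}).$$

\begin{lemma}\label{lem:loss}
If the value of $r$ at a passage is $\eps$-damping, then its value at the next passage is smaller by at least $\eps^2/3$.
\end{lemma}

\begin{proof}
Normalize the angle so that $\theta=-\pi/2$ at the passage. We first claim that $|w|>\eps^8$ at some time with $\theta\in[-\pi,0]$.

Suppose not. Then the trajectory gives a solution $(u,v)$ of \eqref{eq:scaled} on $[-T,T]$ with $|v|\le1$, $u(0)=u_0$ and $|u|\le2$. On each half of $[-T,T]$, let $\omega(\tau)=\|\Phi(\tau,\pm T)\|$, and let $m$ be the supremum of $(|u-u_\pm|+|v-v_\pm|)/\omega$. The weight $\omega$ decreases as $\tau$ moves towards $0$, and $\|\Phi(\tau,s)\|\,\omega(s)=\omega(\tau)$. Subtracting \eqref{eq:bvp} from the integral form of \eqref{eq:scaled} therefore gives
$$|u-u_\pm|\le C\eps m\,\omega,\qquad |v-v_\pm|\le\big(|v(\pm T)|+C\eps m\big)\,\omega.$$
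Hence $m\le2$. By \eqref{eq:integrals}, $\omega(0)\le\exp(-\frac32\eps^{-5})$. So $|\Delta_\eps(u_0)|\le4\exp(-\frac32\eps^{-5})$, contrary to the hypothesis. This proves the claim.

For $\theta\in[-3\pi/2,-\pi/2]$ we have $x\le0$. The upper bound in \eqref{eq:w} then shows that $|w|\le\exp(-\eps^{-5})+C\eps^{18}<\eps^8$ for $\theta\in[-\pi,-\pi/2]$. Thus $|w(t_1)|>\eps^8$ at a time $t_1$ with $\theta\in(-\pi/2,0]$.

Let $t_2$ be the time at which $\theta=\pi/2$. On $[t_1,t_2]$ we have $x\ge0$, so $\frac{d}{dt}|w|\ge-C\eps^{24}$ whenever $|w|\le\eps^8$. Since $t_2-t_1=O(\eps^{-6})$, it follows that $|w|\ge\eps^8/2$ on this interval. Dividing the lower bound in \eqref{eq:w} by $|w|$ and integrating, we get
$$2\int_{t_1}^{t_2}|w|^2dt\ \ge\ \tfrac32\eps^{-5}-8\log(1/\eps)-C\eps^{10}\ \ge\ \eps^{-5}.$$
By \eqref{eq:polar}, the change in $r$ from this passage to the next is at most $C\eps^{11}-(1-C\eps)\eps^2/2\le-\eps^2/3$.
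\end{proof}

\begin{lemma}\label{lem:criterion}
(i) If every sufficiently small radius is $\eps$-damping for some $\eps$, then the origin is LAS.

(ii) If for arbitrarily small $\eps$ there is an interval of length $\eps^{21/2}$ consisting of $\eps$-damping radii, then the origin is stable.
\end{lemma}

\begin{proof}
Take a trajectory that enters $K$ close to the origin, and let $\rho_1,\rho_2,\dots$ be the values of $r$ at its passages. Before the first passage, and between consecutive passages, $r$ at most doubles.

In case (i), Lemma~\ref{lem:loss} gives $\rho_{j+1}\le\rho_j-\rho_j^2/4$. So the $\rho_j$ decrease to zero.

In case (ii), let $[a,b]$ be the interval and suppose that $\rho_1<a$. If $\rho_j<a$, then $\rho_{j+1}\le a+C\eps^{11}<b$. If $\rho_j\in[a,b]$, then $\rho_{j+1}<\rho_j$ by Lemma~\ref{lem:loss}. Hence $\rho_j\le b$ for all $j$, and the trajectory stays in $K\cap\{r\le3\eps\}$.
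\end{proof}

We will bound the gap from below twice, and both times we use the following limit.

\begin{lemma}\label{lem:gauss}
Let $G_\eps$ be matrix-valued functions on $[-T,T]$ such that
$$\|G_\eps(\tau)\|\le C\exp\big(-\tfrac12\eps^{-4}(\theta(\tau)+\pi/2)^2\big)$$
and $G_\eps(\tau)\to e^{-\tau^2}e^{-\tau J}$ for each $\tau$ as $\eps\to0$. Then $\int_{-T}^TG_\eps\,d\tau\to\gamma I$, where $\gamma=\sqrt\pi\,e^{-1/4}>1.3$.
\end{lemma}

\begin{proof}
Where $|\theta+\pi/2|\le1$ we have $d\theta/d\tau\ge\eps^2/4$, so $\|G_\eps\|\le Ce^{-\tau^2/32}$. The rest of $[-T,T]$ contributes $O(\eps^{-6}\exp(-\eps^{-4}/2))$. Dominated convergence gives the limit $\int e^{-\tau^2}(\cos\tau\,I-\sin\tau\,J)\,d\tau=\gamma I$.
\end{proof}

To verify the pointwise limit in the applications, note that for each fixed $\tau$ we have $\eps^{-2}(\theta(\tau)+\pi/2)\to\tau$ and $\Phi(0,\tau)\to e^{-\tau J}$.

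\subsection{Proof of part (c)}

Let $\nu_d$, for $d>\ell$, be independent random vectors, uniformly distributed in the unit disk of $\R^2$. The vector field
$$f_+=F+\Big(0,\ \sum_{d>\ell}\nu_d\,\frac{y^{2d}}{d!}\Big)$$
is entire and has the same $\ell$-jet as $f$. It satisfies the assumptions of Section~\ref{sec:turn} uniformly in the $\nu_d$. We show that it is almost surely LAS.

Fix a small $\eps$ and put $d=\lfloor\eps^{-4}\rfloor$. Freeze all coefficients other than $\nu=\nu_d$. This coefficient enters \eqref{eq:scaled} only through a term $\kappa B\nu$ of $N_v$, where
$$\kappa=\frac{\eps^{2d-8}}{d!},\qquad B=\Big(\frac r\eps\Big)^{2d}\,\frac{\Omega(\theta,\eps)}{\dot\theta}\,\sin^{2d}\theta=(1+O(\eps^3))\sin^{2d}\theta.$$
We have $\sin^{2d}\theta\le\exp(-d(\theta+\pi/2)^2)$ on $[-\pi,0]$, and $\sin^{2d}\theta(\tau)\to e^{-\tau^2}$. As in the proof of Lemma~\ref{lem:gauss}, $\int|B|\,d\tau$ is bounded.

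Differentiating \eqref{eq:bvp} in $\nu$ now shows that the derivatives of $u_\pm$ and $v_\pm$ are $O(\kappa)$. Differentiating \eqref{eq:gap} and applying Lemma~\ref{lem:gauss}, we obtain
$$\frac{\partial\Delta_\eps}{\partial\nu}=\kappa\Big(\int_{-T}^T\Phi(0,\tau)B\,d\tau+O(\eps)\Big)=\kappa\,(\gamma I+o(1)),$$
uniformly in $u_0\in[-1,1]$ and in all the coefficients. Since the disk is convex,
\begin{equation}\label{eq:expansion}
|\Delta_\eps(u_0;\nu)-\Delta_\eps(u_0;\nu')|\ge\kappa|\nu-\nu'|.
\end{equation}

Let $\delta=\exp(-\eps^{-5})$, and take a $\delta$-dense set of at most $3/\delta$ points in $[-1,1]$. By Cauchy's estimates, $\Delta_\eps$ is Lipschitz on $[-1,1]$ with an absolute constant. So if $|\Delta_\eps|\le\delta$ somewhere on $[-1,1]$, then $|\Delta_\eps|\le C\delta$ at one of the chosen points. By \eqref{eq:expansion}, for each chosen point this confines $\nu$ to a set of area at most $C\delta^2/\kappa^2$. Since $\log(1/\kappa)=O(\eps^{-4}\log(1/\eps))$, the probability that some radius in $[\eps-\eps^8,\eps+\eps^8]$ fails to be $\eps$-damping is at most
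$$C\delta/\kappa^2\le\exp(-\eps^{-5}/2).$$

Take $\eps_j=j^{-1/7}$. The intervals $[\eps_j-\eps_j^8,\eps_j+\eps_j^8]$ cover all small radii, because $\eps_j-\eps_{j+1}\le\eps_j^8/7$. The probabilities above are summable in $j$. By the Borel--Cantelli lemma, the hypothesis of Lemma~\ref{lem:criterion}(i) holds almost surely. \qed

\subsection{Proof of part (b)}

With finitely many coefficients at our disposal we cannot use a new monomial at each scale. Instead, we show that the gap is large for a huge \emph{complex} value of one coefficient, and carry this information back to real values by analyticity. We need the following standard form of Cartan's estimate (cf.\ \cite{levin}).

\begin{lemma}\label{lem:cartan}
Let $\varphi$ be holomorphic on $\{|\zeta|<4\}$ with $|\varphi|\le1$. Suppose that $|\varphi(\zeta_0)|\ge e^{-A}$ for some $|\zeta_0|\le1$ and some $A\ge1$, and let $0<\eta<1/2$. Then $|\varphi|\ge\eta^{CA}$ on $[-1,1]$ outside at most $CA$ intervals of length $2\eta$, where $C$ is an absolute constant.
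\end{lemma}

\begin{proof}
Let $\zeta_1,\dots,\zeta_k$ be the zeros of $\varphi$ in $\{|\zeta|\le2\}$, with multiplicity, and write
$$\varphi(\zeta)=\psi(\zeta)\prod_{j=1}^k\frac{3(\zeta-\zeta_j)}{9-\bar\zeta_j\zeta}.$$
By the maximum principle, $|\psi|\le1$ on $\{|\zeta|\le3\}$. Each factor of the product has modulus at most $9/11$ at $\zeta_0$. Hence $k\le CA$ and $|\psi(\zeta_0)|\ge e^{-A}$. Harnack's inequality for $-\log|\psi|$ on $\{|\zeta|<2\}$ gives $|\psi|\ge e^{-CA}$ on $[-1,1]$. At a point of $[-1,1]$ at distance at least $\eta$ from all the $\zeta_j$, each factor has modulus at least $3\eta/11\ge\eta^3$.
\end{proof}

Let $h$ and $f_-$ be as in Section~\ref{sec:unstable}, let $e_1=(1,0)$, and fix an integer $L$ with $2L>\ell$. Take $D$ at least as large as the degrees of $f_-$ and of the vector fields
$$P_1=\big(0,\ |z|^{2L}e_1\big),\qquad P_2=\big(0,\ |z|^{2L}(y^2+|z|^{10})(w-h(z))\big).$$
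Complete $P_1,P_2$ to a basis $P_1,\dots,P_k$ of the space of polynomial vector fields of degree at most $D$ with zero $\ell$-jet. The vector fields in part (b) are $f_-+\sum\mu_iP_i$ with $\mu\in\R^k$.

The polynomial change of variables $w\mapsto w-h(z)$ preserves stability and the 23-jet. After making it, the plane $\{w=0\}$ is invariant under $f_-$, and $P_1,P_2$ are given by the same formulas with $h=0$.

Fix $R\ge1$. It suffices to treat $\mu\in[-R,R]^k$. The gap function $\Delta_\eps(u_0;\mu)$ is holomorphic and bounded by $1$ for $|u_0|<4$ and $|\mu_i|<4R$. From now on constants may depend on the family and on $R$, and we write $\Lambda=\log(1/\eps)$.

\medskip
\emph{Step 1: the first component $\Delta^1_\eps$ satisfies}
\begin{equation}\label{eq:seed}
\max_{|\mu_i|\le1}|\Delta^1_\eps(0;\mu)|\ge\exp(-C\eps^{-2}\Lambda^2).
\end{equation}

Take $u_0=0$ and $\mu_3=\dots=\mu_k=0$. When $\mu_1=0$ we have $N_v(\tau,u,0)=0$ for all $u$. The solutions of \eqref{eq:bvp} then have $v_\pm=0$, and $u_\pm$ are real and independent of $\mu_2$. Along these solutions, put
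$$b(\tau)=\Big(\frac r\eps\Big)^{2L}\frac{\Omega(\theta,\eps)}{\dot\theta}=1+O(\eps^7),\qquad \xi=\eps^{2L}\mu_2.$$
The derivative $q=\partial v_\pm/\partial\mu_1$ at $\mu_1=0$ vanishes at $\pm T$ and solves
$$\frac{dq}{d\tau}=\big(J+\eps\cos\theta+E(\tau)\big)q+\xi\,b\,\Omega(\theta,r)\,q+\eps^{2L-8}\,b\,e_1,$$
where the matrix $E=O(\eps^7)$ does not depend on $\mu_2$. Let $\Psi(\tau)$ be the transition matrix from time $\tau$ to time $0$ of $J+\eps\cos\theta+E$. Then $\|\Psi\|\le2$, and $\Psi(\tau)\to e^{-\tau J}$ for each $\tau$. The coefficient of $\xi q$ is a scalar, so
$$\frac{\partial\Delta^1_\eps}{\partial\mu_1}\Big|_{\mu_1=0}=\eps^{2L-8}M(\xi),\qquad
M(\xi)=\int_{-T}^Te^{-\xi\phi(\tau)}\,b(\tau)\,\langle e_1,\Psi(\tau)e_1\rangle\,d\tau,$$
where
$$\phi(\tau)=\int_0^\tau b\,\Omega(\theta,r)\,ds=(1+O(\eps^7))\big(\theta(\tau)+\pi/2\big).$$

The last formula for $M$ defines an entire function. Since $\phi$ is real and $|\phi|\le2$, it satisfies $|M(\xi)|\le C\eps^{-6}e^{2|\operatorname{Re}\xi|}$. Averaging along the imaginary axis and using Lemma~\ref{lem:gauss}, we find
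$$\frac1{\sqrt\pi}\int_{\R}M(2i\eps^{-2}s)\,e^{-s^2}ds=\int_{-T}^Te^{-\eps^{-4}\phi^2}\,b\,\langle e_1,\Psi e_1\rangle\,d\tau\ \longrightarrow\ \gamma.$$
The range $|s|>\Lambda$ contributes $o(1)$ to the left-hand side. Writing $m(\rho)=\max_{|\xi|\le\rho}|M(\xi)|$ and $\rho_*=2\eps^{-2}\Lambda$, we conclude that $m(\rho_*)\ge1$.

Hadamard's three-circles theorem, with radii $\eps^{2L}<\rho_*<e\rho_*$, gives
$$0\le\log m(\rho_*)\le\beta\log m(\eps^{2L})+(1-\beta)\log m(e\rho_*),\qquad \beta=\frac1{\log(e\rho_*\eps^{-2L})}.$$
Here $1/\beta=O(\Lambda)$ and $\log m(e\rho_*)=O(\eps^{-2}\Lambda)$. Therefore $m(\eps^{2L})\ge\exp(-C\eps^{-2}\Lambda^2)$. The disk $|\xi|\le\eps^{2L}$ corresponds to $|\mu_2|\le1$, so Cauchy's estimate in $\mu_1$ yields \eqref{eq:seed}.

\medskip
\emph{Step 2: from one complex parameter value to most real ones.}

Start from a point at which the maximum in \eqref{eq:seed} is attained, and replace its coordinates by real ones, one at a time. At each step we apply Lemma~\ref{lem:cartan} in the variable $\mu_i/R$, with $\eta=\eps^3$. If the current lower bound is $e^{-A}$, the step discards a set of values of $\mu_i$ of measure at most $CA\eps^3$, and replaces $A$ by $CA\Lambda$. After $k$ steps, Fubini's theorem shows that
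\begin{equation}\label{eq:most}
|\Delta^1_\eps(0;\mu)|\ge e^{-A},\qquad A=C\eps^{-2}\Lambda^{k+2},
\end{equation}
for all $\mu\in[-R,R]^k$ outside a set of measure at most $CA\eps^3\le\eps^{1/2}$. These measures are summable along $\eps=2^{-j}$. So for almost every $\mu$, the bound \eqref{eq:most} holds for $\eps=2^{-j}$ and all large $j$.

\medskip
\emph{Step 3: an interval of damping radii.}

For such $\mu$ and $\eps$, apply Lemma~\ref{lem:cartan} once more, in the variable $u_0$ and with $\eta=\eps^3$. The discarded intervals number at most $CA$ and have total length $o(1)$. The rest of $[-1,1]$ therefore contains an interval of length $\eps^{5/2}$. On this interval
$$|\Delta_\eps|\ge\exp(-CA\Lambda)>\exp(-\eps^{-5}).$$
The corresponding radii form an interval of length $\eps^{21/2}$ and are $\eps$-damping. By Lemma~\ref{lem:criterion}(ii), the origin is stable. This completes the proof of Theorem~\ref{thm:main}. \qed

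\subsection{Proof of Corollary~\ref{cor:codim}}

Let $c$ be the dimension of the space of 23-jets of vector fields on $\R^n$ that vanish at the origin. We claim that every extension of the 23-jet of
$$\dot X=f_0(X),\qquad \dot Y=-Y,\qquad (X,Y)\in\R^4\times\R^{n-4},$$
is neutral. These extensions form an affine subspace of codimension $c$. For $n=4$ the claim is Theorem~\ref{thm:main}(a) and (c).

For $n>4$, let $(G_X,G_Y)$ be a polynomial representative of an extension of order $\ell$, and let $A_0=Df_0(0)$. The operator $p\mapsto p+Dp\cdot A_0X$ is invertible on homogeneous polynomials, because its second term has purely imaginary spectrum. As in Section~\ref{sec:unstable}, there is thus a polynomial $H=O(|X|^{24})$ such that, with $f(X)=G_X(X,H(X))$,
$$G_Y(X,H(X))-DH(X)f(X)=O(|X|^{\ell+1}).$$
The field $f$ has the same 23-jet as $f_0$. If $\tilde f$ has the same $\ell$-jet as $f$, then
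$$\big(G_X+\tilde f(X)-f(X),\ \ G_Y+DH(X)\tilde f(X)-G_Y(X,H(X))\big)$$
has the same $\ell$-jet as $(G_X,G_Y)$. The graph of $H$ is a center manifold of this field, and the dynamics on it are given by $\tilde f$. By the reduction principle \cite{carr}, the origin is unstable, stable or LAS whenever it is so for $\tilde f$. Theorem~\ref{thm:main} now gives the claim.

Finally, consider the $c$-parameter family obtained by adding to $(f_0,-Y)$ an arbitrary polynomial vector field of degree at most 23 that vanishes at the origin. Take any analytic family with an equilibrium at the origin that is $C^{24}$-close to it, jointly in the state and the parameters. The map from parameters to 23-jets is then $C^1$-close to a translation, so it attains the 23-jet of $(f_0,-Y)$. All jets of the corresponding member are neutral, since a truncation of a neutral jet is neutral. \qed

\medskip
We have made no attempt to minimize the order 23 or the codimension $c$, and we do not know whether the dimension can be lowered to three. Two further questions concern the stable representatives. The polynomial vector fields of Theorem~\ref{thm:main}(b) are shown to be stable but not asymptotically stable, and the argument does not produce rational coefficients. The asymptotically stable fields of Theorem~\ref{thm:main}(c) are entire rather than polynomial. It remains open whether every rational extension of our jet is shared by an LAS polynomial vector field with rational coefficients.

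\begin{thebibliography}{99}

\bibitem{arnold_local}
V.~I. Arnold, ``Local problems of analysis,'' {\em Vestnik Moskov. Univ. Ser. I Mat. Mekh.}, no.~2, pp.~52--56, 1970.

\bibitem{arnold_ilyashenko}
V.~I. Arnold and Yu.~S. Ilyashenko, ``Ordinary differential equations,'' in {\em Dynamical Systems I}, Encyclopaedia of Mathematical Sciences, Springer, 1988.

\bibitem{arnold_unsolvability}
V.~I. Arnold, ``Algebraic unsolvability of the problem of Lyapunov stability and the problem of topological classification of singular points of an analytic system of differential equations,'' {\em Functional Analysis and Its Applications}, vol.~4, pp.~173--180, 1970.

\bibitem{ilyashenko}
Yu.~S. Ilyashenko, ``Analytic unsolvability of the stability problem and the problem of topological classification of the singular points of analytic systems of differential equations,'' {\em Math. USSR-Sbornik}, vol.~28, 1976.

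\bibitem{arnold_problems}
V.~I. Arnold, ``Problems of present day mathematics, XVII (Dynamical systems and differential equations),'' {\em Proc. Symp. Pure Math.}, vol.~28, p.~59, 1976.

\bibitem{korda}
M.~Korda, ``Lyapunov stability of polynomial vector fields is undecidable,'' arXiv:2609.22058, 2026.

\bibitem{sll}
I.~O. Shevchenko, J.~Liu, and X.~Liu, ``Global asymptotic stability of homogeneous polynomial vector fields is undecidable,'' arXiv:2610.12434, 2026.

\bibitem{akp}
A.~A. Ahmadi, M.~Krstic, and P.~A. Parrilo, ``A globally asymptotically stable polynomial vector field with no polynomial Lyapunov function,'' in {\em Proceedings of the IEEE Conference on Decision and Control}, pp.~7579--7580, 2011.

\bibitem{bacciotti_rosier}
A.~Bacciotti and L.~Rosier, {\em Liapunov Functions and Stability in Control Theory}. Springer, 2006.

\bibitem{aek}
A.~A. Ahmadi and B.~El~Khadir, ``A globally asymptotically stable polynomial vector field with rational coefficients and no local polynomial Lyapunov function,'' arXiv:1803.06087, 2018.

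\bibitem{liu_fitzsimmons}
J.~Liu and M.~Fitzsimmons, ``A globally asymptotically stable planar homogeneous polynomial vector field with no polynomial Lyapunov function,'' arXiv:2607.16171, 2026.

\bibitem{aek_homogeneous}
A.~A. Ahmadi and B.~El~Khadir, ``On algebraic proofs of stability for homogeneous vector fields,'' arXiv:1803.01877, 2018.

\bibitem{takens}
F.~Takens, ``A nonstabilizable jet of a singularity of a vector field,'' in {\em Dynamical Systems} (M.~M. Peixoto, ed.), Academic Press, 1973.

\bibitem{takens_analytic}
F.~Takens, ``A nonstabilisable jet of a singularity of a vector field; the analytic case,'' in {\em Algebraic and Differential Topology -- Global Differential Geometry}, Teubner, 1984.

\bibitem{shishkova}
M.~A. Shishkova, ``Examination of a system of differential equations with a small parameter in the highest derivatives,'' {\em Dokl. Akad. Nauk SSSR}, vol.~209, pp.~576--579, 1973.

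\bibitem{neishtadt}
A.~I. Neishtadt, ``Persistence of stability loss for dynamical bifurcations I, II,'' {\em Differential Equations}, vol.~23, 1987, and vol.~24, 1988.

\bibitem{bierstone_milman}
E.~Bierstone and P.~D. Milman, ``Semianalytic and subanalytic sets,'' {\em Publ. Math. IH\'ES}, vol.~67, pp.~5--42, 1988.

\bibitem{levin}
B.~Ya. Levin, {\em Lectures on Entire Functions}. American Mathematical Society, 1996.

\bibitem{carr}
J.~Carr, {\em Applications of Centre Manifold Theory}. Springer, 1981.

\end{thebibliography}
\end{document}
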